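\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sy}{\mathbb S}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Jc}{\mathcal J}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Wc}{\mathcal W}
\newcommand{\bg}{\mathbf g}
\newcommand{\e}{\epsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{\bf SRB measures with extensive entropy\\ for the Navier--Stokes equations}
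\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the incompressible Navier--Stokes equations on tori of dimension $d=2,3$, without friction, driven by smooth time-periodic forces. On tori of arbitrarily large side $L$ we construct uniformly hyperbolic attractors carrying ergodic SRB measures with exactly $L^d$ positive Lyapunov exponents and entropy proportional to $L^d$. The period, the gradient of the force and the velocity gradients on the attractor are bounded independently of $L$. It follows that the upper bounds of Ruelle and Lieb for the entropy and the number of unstable directions of a viscous flow are attained, up to constants, by SRB measures. The main obstacle is that conservation of momentum leaves long waves without a spectral gap. We overcome it by showing that a hierarchy of prescribed stirring motions acts on these waves like a fractional Laplacian of order less than one.
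\end{abstract}

\tableofcontents

\vskip .5in

One aim of smooth ergodic theory in infinite dimensions is to describe turbulent fluids. This paper shows that its central objects, SRB measures, occur in the Navier--Stokes equations with as much entropy and as many unstable directions as the dissipation of energy allows.

Eckmann and Ruelle \cite{ER} proposed to describe a turbulent flow by an invariant measure governing the time averages of typical solutions, and to quantify its complexity by entropy and Lyapunov exponents. Two parts of this proposal are in place. The first is a theory of SRB measures in Banach spaces. Blumenthal and Young \cite{BY} proved that, when no exponent vanishes, these are the measures whose entropy equals the rate of unstable volume growth. They showed in \cite{BY2} that such measures are observable, in the sense that their basins meet suitably placed finite dimensional discs in sets of positive volume. Lian, Liu and Lu \cite{LLL} constructed SRB measures on partially hyperbolic attractors, and pointed to the difficulty of finding concrete equations with such attractors. The second part is a bound on volume growth in terms of energy dissipation, due to Ruelle \cite{R1,R2} and Lieb \cite{Lieb}. This bound is \emph{extensive}. It allows a bounded number of unstable directions per cell of Kolmogorov size, and a bounded entropy per cell and per Kolmogorov time. In three dimensions this is the Landau--Lifshitz count of degrees of freedom.

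Whether any SRB measure comes near these bounds is a separate question. The lower bounds for the dimension of global attractors in \cite{Liu,KISZ} count unstable directions of steady states, which carry no entropy and are not observed. The SRB measures found for forced parabolic equations in \cite{LWY} have one positive exponent. Cadiot \cite{Cad} recently gave a computer-assisted proof of a horseshoe for a Kolmogorov flow at one viscosity, and Bedrossian and Punshon-Smith \cite{BPS} obtained a positive exponent for stochastic Galerkin truncations. The closest earlier work is that of Mielke and Zelik \cite{MZ}, who found space-time chaos in the sense of Bunimovich and Sinai \cite{BS} in a perturbed Swift--Hohenberg equation. They used weakly interacting pulses on an exponentially stable background. A fluid on a large torus has no such background.

\bigskip\noindent
{\it Technical issues associated with large volumes of fluid}

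\smallskip
The plan is to put a chaotic map in each unit cell. One difficulty is that the force is a given function of time and cannot respond to the state. We show that such forces nevertheless approximate any smooth local feedback, with errors and amplitudes independent of the size of the torus.

The more serious difficulty comes from conservation of momentum. However well a cell is designed, it exerts a small stress $\sigma$ depending on its state. An attractor must accommodate all itineraries of all cells, including those for which these stresses are coherent over long distances. The heat flow reduces $\dv\sigma$ only at the nonintegrable rate $t^{-1/2}$, so the large scale velocity can build up and sweep the cells away. Dissipation of order less than one would give an integrable rate. We produce it by stirring the fluid at every dyadic scale, with strains that are summable over the scales.

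Several ingredients have precedents. Short, strong forces are used in the control theory of Agrachev and Sarychev \cite{AS}, and brackets of control operators in bilinear control, for instance in \cite{DN}. The Lie algebra of the linearized Galerkin equations is studied in \cite{BPS}. The mean stress in Step 2 of Section 3 is the anisotropic kinetic alpha effect of Frisch, She and Sulem \cite{FSS}. Armstrong and Vicol \cite{AV} use a hierarchy of flows to raise the diffusivity of a passive scalar. For the realization of prescribed finite dimensional dynamics in parabolic equations, see Pol\'a\v cik \cite{Pol}.

\bigskip
Section 1 states the results. Section 2 collects estimates that are uniform in the size of the torus, and Section 3 identifies a class of operators generated by the linearized Euler flow. These operators yield nonlinear feedback in Section 4 and the damping of long waves in Section 5. The theorems are proved in Section 6.

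\section{Statement of Results}

{\bf Setting.} Let $d\in\{2,3\}$. On $\R^d/L\Z^d$ we consider
\begin{equation}\label{NS}
\partial_tu+\PP(u\cdot\nabla u)=\nu\Delta u+F ,
\end{equation}
where $\PP$ is the Leray projection, $u$ and $F$ are divergence free with zero mean, and $F$ is smooth and $T$-periodic in time. The phase space $\Bc$ is the closure of the smooth such fields in the H\"older space $C^{2,1/2}$, and $f$ is the time-$T$ map. For $d=3$ it is defined on the open set of data whose strong solutions exist up to time $T$.

\begin{defn}
A compact set $\Lambda=f(\Lambda)$ is a \emph{hyperbolic attractor} if $\Lambda=\bigcap_{n\ge0}f^n(U)$ for an open neighborhood $U$, and there is a continuous splitting $\Bc=E^u_x\oplus E^s_x$ over $\Lambda$, with $df\,E^u=E^u$ and $df\,E^s\subset E^s$, such that an iterate of $df$ uniformly expands $E^u$ and uniformly contracts $E^s$. Following \cite{BY}, an invariant probability measure is \emph{SRB} if it has a positive Lyapunov exponent almost everywhere and absolutely continuous conditional measures on unstable manifolds.
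\end{defn}

The following bounds say that the forcing and the flow have the same local intensity in all volumes. The constants in them will not depend on $L$.
\begin{itemize}
\item[(B1)] $|\partial_t^i\nabla^kF|\le K_{i,k}$ for all $i\ge0$ and $k\ge1$.
\item[(B2)] $|\nabla^ku|\le K_k$ for all $k\ge1$.
\end{itemize}

\noindent{\bf Theorem 1.} {\it Let $\nu=1$. There is $T>0$ such that for every sufficiently large power of two $L$ there is a smooth $T$-periodic force satisfying {\rm(B1)} for which $f$ has a hyperbolic attractor $\Lambda$ with the following properties.
\begin{itemize}
\item[(a)] Solutions starting in $\Lambda$ satisfy {\rm(B2)} at all times.
\item[(b)] Every invariant measure on $\Lambda$ has exactly $L^d$ positive Lyapunov exponents, counted with multiplicity. They lie in $[\log1.9,\log2.1]$, and the other exponents are negative.
\item[(c)] $\Lambda$ carries an ergodic SRB measure $\mu$, and $\ L^d\log1.9\le h_\mu(f)\le L^d\log2.1$.
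\end{itemize}}

Theorem 1 is deduced from a general realization result. A \emph{lattice map} is a map of the form $\bg(z)_n=g((z_{n+k})_{|k|\le r})$, where $z_n\in\R^m$, $n\in(\Z/L\Z)^d$, and $g$ is smooth and independent of $L$. We use the norm $\|z\|=\max_n|z_n|$, and the maximum norm on products.

\bigskip\noindent{\bf Theorem 2.} {\it Let $\nu=1$, let $\bg$ be a lattice map, and let $R\ge1$, $\delta>0$. There is $T>0$ such that for every sufficiently large power of two $L$ there are a smooth $T$-periodic force satisfying {\rm(B1)}, a Banach space $Y$, linear coordinates $(z,y)\in(\R^m)^{L^d}\times Y$ on $\Bc$, and $\theta<1$, with the following property. The map $f=(f_1,f_2)$ is defined on $\Wc=\{\|z\|\le R,\ \|y\|\le1\}$, and there
\[
\|f_1-\bg\|\le\delta,\qquad \|df_1-d\bg\|\le\delta,\qquad \|f_2\|\le\theta,\qquad\|df_2\|\le\theta .
\]
Solutions starting in $\Wc\cap f(\Wc)$ satisfy {\rm(B2)} for $0\le t\le T$.}

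\bigskip
To compare with the known upper bounds, take $L=1$ and any $\nu,\varepsilon>0$. Let $\ell_K=(\nu^3/\varepsilon)^{1/4}$ and $t_K=(\nu/\varepsilon)^{1/2}$ be the Kolmogorov scales. Consider all smooth time-periodic forces and all compactly supported ergodic measures $\mu$ whose solutions satisfy $\nu|\nabla u|^2\le\varepsilon$. Write $n_\mu$ for the number of positive exponents. The Ruelle--Lieb bounds, which in fact need only an integral bound on the dissipation, give
\begin{equation}\label{RL}
n_\mu\le C\ell_K^{-d},\qquad h_\mu(f)/T\le C\ell_K^{-d}\,t_K^{-1}.
\end{equation}

\noindent{\bf Corollary 3.} {\it There is $c>0$ such that whenever $\ell_K\le c$, this class contains an SRB measure on a hyperbolic attractor with
\[
n_\mu\ge c\,\ell_K^{-d},\qquad h_\mu(f)/T\ge c\,\ell_K^{-d}\,t_K^{-1}.
\]}

Thus for $d=3$ and fixed $\varepsilon$, the largest number of positive exponents of an SRB measure in this class is of order $\nu^{-9/4}$, and the largest entropy per unit time is of order $\nu^{-11/4}$. For $d=2$ the orders are $\nu^{-3/2}$ and $\nu^{-2}$.

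These are existence results for forces designed for the purpose, and they say nothing about steady or generic forces. Condition (B1) bounds the forcing in the vorticity equation, but the slowly varying part of $F$ itself grows with $L$. We do not prove that this growth can be avoided.

\section{Estimates Uniform in the Volume (mostly review)}

We take $\nu=1$ until Sect.~6.3, and regard fields on tori as periodic fields on $\R^d$.

\subsection{Norms for states and for errors}

Let $\Vc$ be the space of smooth divergence free fields of zero mean whose period is a power of two. An estimate on $\Vc$ holds on all our tori at once. Let $P_q$, $q\in\Z$, be the homogeneous Littlewood--Paley projections to $\frac34 2^q\le|\xi|\le\frac83 2^q$, and let $\Cc^s=B^s_{\infty,\infty}(\R^d)$ be the inhomogeneous H\"older--Besov spaces \cite{BCD}. For $s\ge2$ put
\[
\|v\|_s=\sup_q\,\max(2^{-q/4},2^{sq})\|P_qv\|_\infty,\qquad
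[v]_s=\sup_q\,\max(2^{-q/2},2^{sq})\|P_qv\|_\infty .
\]
The first norm will measure states, and the second errors. A subset of $\Vc$ is \emph{bounded} if every $\|\cdot\|_s$ is bounded on it. For such a set $X$ and maps $\Phi,\Phi'$, let
\[
\dist_{X,s}(\Phi,\Phi')=\sup_{v,w\in X}\big([\Phi(v)-\Phi'(v)]_s+[d\Phi_vw-d\Phi'_vw]_s\big).
\]

Let $\Sy$ be the space of traceless symmetric matrices, and $u\odot v$ the traceless part of $u\otimes v+v\otimes u$. For an $\Sy$-valued $\sigma$ put $D\sigma=\PP\dv\sigma$. Divergence free fields satisfy
\[
D(u\odot v)=\PP(u\cdot\nabla v+v\cdot\nabla u),\qquad \Delta u=D(\nabla u+\nabla u^T).
\]
The symbol of $D$ is homogeneous of degree one, so $\|P_qD\sigma\|_\infty\le C2^q\|P_q\sigma\|_\infty$. Hence $D$ maps $\Cc^{s+1}$ to $\Cc^s$ for every real $s$, and for $s\ge2$,
\begin{equation}\label{norms}
\|v\|_{\Cc^s}\le C\|v\|_s\le C[v]_s,\qquad [D\sigma]_s\le C\|\sigma\|_{\Cc^{s+1}}.
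\end{equation}
Let $\Nc$ be the fundamental solution of $\Delta$. Away from $\supp\sigma$,
\[
D\sigma(x)=\int\Kc(x-y)\sigma(y)\,dy,\qquad \Kc(x)\sigma=-\sum_{i,j}\sigma_{ij}\nabla\partial_i\partial_j\Nc(x).
\]
The kernel $\Kc$ is odd and homogeneous of degree $-d-1$. In particular, if $\chi_1,\chi_2$ are smooth periodic functions with disjoint supports, then
\begin{equation}\label{smoothing}
\chi_1D\chi_2:\Cc^s\to\Cc^{s'}\quad\text{is bounded for all real }s,s'.
\end{equation}

\subsection{Fast flows}

The next lemma is a variant of standard transport estimates. It involves only the gradient of $a$, which is what will allow large scale stirring. The proof is in the Appendix.

\begin{lem}\label{apriori}
Let $s\ge2$ and $\tau,\tau'\ge0$, and let $a(t),r(t),v(t)\in\Vc$ satisfy
\[
\partial_tv=\tau\Delta v-D(a\odot v)-\tfrac{\tau'}2D(v\odot v)+r .
\]
Then
\[
\|v(t)\|_s\le\|v(0)\|_s+\int_0^t\Big(C_s\big(\|\nabla a\|_{\Cc^s}+\tau'\|v\|_2\big)\|v\|_s+\|r\|_s\Big).
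\]
If $\tau'=0$, the same holds with $[\cdot]_s$ in place of $\|\cdot\|_s$. If $\tau=\tau'=0$ and $a\in\Vc$ is fixed, the equation is well posed for divergence free data and sources in $\Cc^s$, for every real $s$.
\end{lem}

A \emph{path} is a smooth field $a(t)\in\Vc$, $0\le t\le1$, with a fixed spatial period, vanishing near $t=0$ and $t=1$. Its \emph{Euler map} is the time-one map of $\partial_tv=-D(a\odot v)$.

\begin{lem}\label{fast}
Let $a$ be a path with Euler map $E$. Let $\Phi_\tau$ be the time-$\tau$ map of \eqref{NS} under the force for which $\tau^{-1}a(t/\tau)$ is a solution. If $X$ is bounded and $\tau$ is small, then $\dist_{X,s}(\Phi_\tau,E)\le C_s\tau$. For data in $X$, the difference $u-\tau^{-1}a(t/\tau)$ and its first variation stay in a bounded set. All bounds depend on $a$ only through the numbers $\int_0^1\|\nabla a\|_{\Cc^k}dt$.
\end{lem}

\begin{proof}
In the time variable $t/\tau$, the difference $v$ and its variation $w$ satisfy
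\[
\partial_tv=-D(a\odot v)+\tau\big(\Delta v-\tfrac12D(v\odot v)\big),\qquad
\partial_tw=-D(a\odot w)+\tau\big(\Delta w-D(v\odot w)\big).
\]
Lemma \ref{apriori} with $s=2$ bounds $v$ on $[0,1]$ if $\tau$ is small. It then bounds all norms of $v$ and $w$. By \eqref{norms}, the terms with a factor $\tau$ are $O(\tau)$ in $[\cdot]_s$. Treat them as sources in Lemma \ref{apriori}.
\end{proof}

\section{Operators Generated by the Linearized Euler Flow}

For $U\in\Vc$, let $E_U$ be the time-one map of $\partial_tv=-D(U\odot v)$. A \emph{word} of period $N$ is a family $h_\e=E_{\e U_l}\cdots E_{\e U_1}$, where the $U_i\in\Vc$ have period $N$. It is the Euler map of the path $\e\sum_ib_i(t)U_i$, where the $b_i$ are successive bump functions of integral one. Products and inverses of words are words, since $E_U^{-1}=E_{-U}$.

Let $\Hc=\operatorname{Hom}(\R^d,\Sy)$. A smooth $\Hc$-valued kernel $k(x,y)$ is \emph{admissible} if it is supported in $r\le|x-y|\le1/r$ for some $r>0$, satisfies $k(x+n,y+n)=k(x,y)$ for $n\in\Z^d$, and obeys
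\begin{equation}\label{trace}
\tr\big(\Kc(x-y)k(x,y)\big)=0 .
\end{equation}
Put $G_kv(x)=\int k(x,y)v(y)\,dy$. We write $\|\cdot\|_{-1\to s}$ for the operator norm from the divergence free fields in $\Cc^{-1}$ to $\Cc^s$.

\begin{prop}\label{linear}
Let $k$ be admissible and $s\ge2$. There is $C$ such that for every sufficiently large power of two $N$ there is a word of period $N$ with
\[
h_\e=I+\e^4D(G_k+R_\e),\qquad\|R_\e\|_{-1\to s}\le CN^{-3}\quad\text{for all small }\e .
\]
\end{prop}

We need some linear algebra, which is checked in the Appendix.

\begin{lem}\label{algebra}
Let $x\ne0$.
\begin{itemize}
\item[(a)] $\Kc(x):\Sy\to\R^d$ is onto.
\item[(b)] The maps $v\mapsto(v\cdot\xi)\,e\odot e$, with $\xi$ a unit vector of rational direction and $e\perp\xi$, span $\Hc$.
\item[(c)] Define $\Theta_x=(\Theta^+_x,\Theta^-_x):\Hc\otimes\Hc\to\Hc\times\Hc$ by $A\otimes B\mapsto(A\Kc(x)B,\,B\Kc(x)A)$. Its rank does not depend on $x$, and its range contains $(k,0)$ whenever $\tr(\Kc(x)k)=0$.
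\end{itemize}
\end{lem}

\begin{proof}[Proof of Proposition \ref{linear}]
Fix $N$. Let $\mathfrak g$ consist of the operators $G$ with all norms $\|G\|_{-1\to s}$ finite and with the following property: for every $s$ and $\delta>0$, some word of period $N$ equals $I+\e^4D(G+R_\e)$, with $\|R_\e\|_{-1\to s}\le\delta$ for small $\e$. Multiplying, inverting and rescaling words shows that $\mathfrak g$ is a real vector space. It is closed under limits in these norms. In Steps 1 and 2, the symbol $O(\cdot)$ refers to operator norms from $\Cc^{s+s_0}$ to $\Cc^s$, for a fixed $s_0$ and every real $s$.

\medskip\noindent{\bf Step 1: Commutators with disjoint supports.}
Put $T_Uv=-U\odot v$. Then $E_{\e U}=I+DK$, where $Kv=\sigma(1)$ and
\[
\partial_t\sigma=\e T_U(v+D\sigma),\qquad\sigma(0)=0.
\]
This defines $Kv$ even when $\dv v\neq0$, because $D\sigma$ solves the equation of Lemma \ref{apriori} with source $\e DT_Uv$. Iterating the equation gives
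\[
K=\e T_U+\tfrac12\e^2T_UDT_U+O(\e^3).
\]
Moreover $K$ is \emph{localized} in $\supp U$: the field $Kv$ is supported there, and depends only on $v$ near that set.

Since $(I+DK)(I+DK')=I+D(K+K'+KDK')$, we obtain
\[
E_{\e U}E_{\e U'}E_{-\e U}E_{-\e U'}=I+DK,\qquad K=\e^2C_{U,U'}+O(\e^3),
\]
where $C_{U,U'}=T_UDT_{U'}-T_{U'}DT_U$ and $K$ is localized in $\supp U\cup\supp U'$. Take two such commutators $g_i=I+DK_i$, with $K_i=\e^2C_i+O(\e^3)$, localized in disjoint closed $N$-periodic sets. Then
\[
g_1g_2g_1^{-1}g_2^{-1}=I+D(K_1DK_2-K_2DK_1)\,g_1^{-1}g_2^{-1}.
\]
By localization, the operator $D$ between $K_1$ and $K_2$ can be replaced by one of the form \eqref{smoothing}. This absorbs all losses of derivatives. As $g_i^{-1}=I+O(\e)$, we conclude that
\begin{equation}\label{bracket}
C_1DC_2-C_2DC_1\in\mathfrak g .
\end{equation}

\noindent{\bf Step 2: High frequencies.}
Let $\xi,e$ be as in Lemma \ref{algebra}(b), let $\chi$ be real, smooth and $N$-periodic, and let $\lambda\to\infty$ with $\lambda\xi\in2\pi\Z^d$. The complex field
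\[
\mathbf U=(i\lambda)^{-1}\dv\big(e^{i\lambda\xi\cdot x}\chi\,(e\otimes\xi-\xi\otimes e)\big)=e^{i\lambda\xi\cdot x}\big(\chi e+O(\lambda^{-1})\big)
\]
is divergence free, has zero mean, and is supported in $\supp\chi$. Let $U$ and $U'$ be its real and imaginary parts. By antisymmetry, for real $v$,
\[
C_{U,U'}v=\operatorname{Im}\big(\overline{\mathbf U}\odot D(\mathbf U\odot v)\big),
\]
in which the oscillating factors cancel.

If $\widehat D$ is the symbol of $D$, then $e^{-i\lambda\xi\cdot x}De^{i\lambda\xi\cdot x}=\widehat D(\lambda\xi)+O(1)$. Indeed, the difference is a Fourier multiplier. Its norm on the inhomogeneous dyadic block of frequency $2^q\ge1$ is at most $C2^q$. For $2^q\ll\lambda$ this follows from Taylor's formula for the symbol. For $2^q\gtrsim\lambda$ it holds because $D$ has norm at most $C2^q$ on bounded functions with frequencies $O(2^q)$.

Now $\widehat D(\lambda\xi)\sigma$ is $i\lambda$ times the projection of $\sigma\xi$ to $\xi^\perp$. Therefore
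\[
\lambda^{-1}C_{U,U'}=\Gamma+O(\lambda^{-1}),\qquad\Gamma v=\chi^2(v\cdot\xi)\,e\odot e .
\]
By \eqref{smoothing} we may pass to the limit in \eqref{bracket}. Every smooth periodic function is a difference of two squares supported in an arbitrarily small neighborhood of its support. Bilinearity and Lemma \ref{algebra}(b) thus give
\begin{equation}\label{Gamma}
\Gamma_1D\Gamma_2-\Gamma_2D\Gamma_1\in\mathfrak g
\end{equation}
for all smooth $N$-periodic $\Hc$-valued functions $\Gamma_1,\Gamma_2$ with disjoint supports.

\medskip\noindent{\bf Step 3: Prescribing the kernel.}
Since $\Kc$ is odd, the operator \eqref{Gamma} has kernel
\begin{equation}\label{kernel}
\Theta^+_{x-y}\Psi(x,y)+\Theta^-_{y-x}\Psi(y,x),
\end{equation}
where $\Psi(x,y)=\Gamma_1(x)\otimes\Gamma_2(y)$. Suppose more generally that $\Psi$ is smooth, $N$-periodic in each variable, and zero near $\{x-y\in N\Z^d\}$. A partition of unity and Fourier series express it as a $C^\infty$ limit of sums of such products, all supported a fixed distance away from that set. So \eqref{kernel} still defines an element of $\mathfrak g$.

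By \eqref{trace} and Lemma \ref{algebra}(c), the pseudoinverse of $\Theta_{x-y}$ provides a smooth $\Psi_0$ with $\Theta_{x-y}\Psi_0(x,y)=(k(x,y),0)$. It has the support and the translation symmetry of $k$. For large $N$, take $\Psi(x,y)=\sum_n\Psi_0(x,y+Nn)$. The term $n=0$ contributes exactly $k$ to \eqref{kernel}. For each $x$, the $n$th term is supported in a set of bounded measure where $|x-y|\ge N|n|/2$, and its derivatives are $O((N|n|)^{-d-1})$. Hence $\mathfrak g$ contains an operator within $CN^{-d-1}\le CN^{-3}$ of $G_k$, with $C$ independent of $N$.
\end{proof}

\section{Preparation I: Feedback from Prescribed Forces}

\begin{defn}
A \emph{kick} is a map $\Phi=I+D\Sigma$ of $\Vc$ with the following property: for every $s$ there is $s'$ such that $(v,w)\mapsto(\Sigma(v),d\Sigma_vw)$ is bounded and Lipschitz from $\Cc^{s'}$-bounded sets to $\Cc^s$.

A kick is \emph{realizable} if for every bounded $X$, every $s$ and every $\delta>0$ there are $\tau<\delta$ and a smooth $\Vc$-valued force, of fixed spatial period and compactly supported in $0<t<\tau$, such that
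\begin{itemize}
\item[(i)] solutions of \eqref{NS} and their first variations, with data in $X$, stay in a bounded set for $0\le t\le\tau$;
\item[(ii)] the time-$\tau$ map is within $\delta$ of $\Phi$ in $\dist_{X,s}$.
\end{itemize}
\end{defn}

A kick that is a limit of realizable kicks in each $\dist_{X,s}$ is realizable. So is a composition $\Phi_2\circ\Phi_1$ of realizable kicks. To see this, note that by \eqref{norms} an error that is small in $[\cdot]_{s'}$ remains small in $[\cdot]_s$ after $\Phi_2$ is applied, and likewise for variations. We first realize $\Phi_1$ to this accuracy, and then realize $\Phi_2$ on the resulting bounded set.

Let $B\subset\R^d$ be closed and $\Z^d$-periodic, and let $\varphi^1,\dots,\varphi^l$ be smooth divergence free fields with compact supports in $B$. A subscript $n\in\Z^d$ on a field denotes translation by $n$. Define the \emph{readings}
\[
\zeta_n(v)=\Big(\int\varphi^i_n\cdot v\Big)_{i\le l}\in\R^l.
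\]
Since $\int\varphi\cdot D\sigma=-\int\nabla\varphi:\sigma$ for divergence free $\varphi$,
\begin{equation}\label{local}
\zeta_n(D\sigma)\ \text{ depends only on the restriction of $\sigma$ to }B .
\end{equation}

\begin{prop}\label{feedback}
For every $p\in C^\infty(\R^l)$ and $S\in C_c^\infty(\R^d\setminus B,\Sy)$, the kick
\[
\Phi_{p,S}(v)=v+D\sum_np(\zeta_n(v))S_n
\]
is realizable.
\end{prop}

\begin{proof}
By \eqref{local} these kicks do not change the readings, so composing them adds their increments. Hence the functions $p$ for which the assertion holds for all $S$ form a vector space $\mathcal P$. It contains the constants: apply the force $\tau^{-1}b(t/\tau)D\sum S_n$, with $b$ a bump function of integral one, and argue as in Lemma \ref{fast}. We show that $\mathcal P$ contains the linear functions and is closed under squaring. It then contains all polynomials by polarization, and all smooth functions by $C^1$ approximation on compact sets.

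\medskip\noindent{\bf (A) Linear functions.}
Let $\varphi$ be one of the $\varphi^i$. The kernel $k_0(x,y)v=(\varphi(y)\cdot v)S(x)$ need not satisfy \eqref{trace}, but it can be corrected. With $\pi(x,y)=\nabla^2\Nc(x-y):S(x)$, we have
\[
\tr(\Kc k_0)=\varphi\cdot\nabla_y\pi=\dv_y(\pi\varphi).
\]
By Lemma \ref{algebra}(a) there is a smooth $\Sy$-valued $\Pi(x,y)$, supported in $\supp S\times\supp\varphi$, with $\Kc(x-y)\Pi=\pi\varphi$. Put $k_1v=k_0v-(v\cdot\nabla_y)\Pi$. For each constant $\sigma$ the field $\Kc\sigma$ is divergence free away from the origin, so
\[
\tr(\Kc k_1)=\dv_y(\pi\varphi)-\dv_y(\Kc\Pi)=0.
\]
The correction does not change the action on divergence free fields. Thus $k=\sum_nk_1(x-n,y-n)$ is admissible, and $I+DG_k$ is the required kick. It equals $\exp(DG_k)$, because $(DG_k)^2=0$ by \eqref{local}.

Take $h_\e$ from Proposition \ref{linear} with $\e^4=1/M$. Telescoping gives
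\[
h_\e^M-\exp(DG_k)=DR,\qquad\|R\|_{-1\to s}\le C(N^{-3}+M^{-1}).
\]
Choose $N$ large, then $M$ large, and apply Lemma \ref{fast} to the Euler map $h_\e^M$.

\medskip\noindent{\bf (B) Squares.}
Let $p\in\mathcal P$. By a partition of unity we may assume that $\supp S$ is so small that there is a closed ball $B'$ of radius less than $1/4$, with $B'+\Z^d$ disjoint from $B$ and from $\supp S$.

Choose $\psi\in C_c^\infty(\operatorname{int}B')$ with $\Delta\psi=x_1+x_2^3$ on a smaller ball. Let $w_0=(-\partial_2\psi,\partial_1\psi)$, with third component zero if $d=3$. Put $S'=\nabla w_0+\nabla w_0^T$ and $w=DS'=\Delta w_0$. Both are supported in $B'$. On the smaller ball $w\cdot\nabla w=(-6x_2,0)$, which is not a gradient. So there is a divergence free $\varphi'\in C_c^\infty(\operatorname{int}B')$ with $\int\varphi'\cdot(w\cdot\nabla w)=1$.

Let $A$ be large. Apply $\Phi_{Ap,S'}$, let the fluid evolve without force for time $A^{-2}$, and apply $\Phi_{-Ap,S'}$. For $v$ in a bounded set, the free evolution starts from $v+AV$, where $V=\sum_np(\zeta_n(v))w_n$. Lemma \ref{apriori} gives $u(t)=O(A)$ in every norm. So $\partial_tu=O(A^2)$, and $u(t)=AV+O(1)$. Hence
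\[
u(A^{-2})=v+AV+D\int_0^{A^{-2}}\big(\nabla u+\nabla u^T-\tfrac12u\odot u\big)\,dt
=v+AV-\tfrac12D(V\odot V)+D\,O(A^{-1}).
\]
Near $B$ the field $V$ vanishes, so the integrand is $O(1)$ there. By \eqref{local} the readings change by only $O(A^{-2})$. The last kick therefore subtracts $AV+D\,O(A^{-1})$.

The variation $\dot u$ satisfies $\partial_t\dot u=\Delta\dot u-D(u\odot\dot u)$. The same reasoning gives $\dot u=A\dot V+O(1)$, with $\dot V$ vanishing near $B$, and then the differentiated form of these expansions. For fixed $A$, Lemma \ref{apriori} shows that the free evolution and its variation depend continuously on errors in $[\cdot]_s$. So the three maps can be composed as above. Letting $A\to\infty$, and replacing $p$ by $\kappa p$, we find that
\[
\Phi^\kappa(v)=v-\tfrac12\kappa^2D\sum_np(\zeta_n(v))^2\,w_n\odot w_n
\]
is realizable for every $\kappa>0$.

By (A), with $B'+\Z^d$ in place of $B$, the kicks $\Phi'_t(v)=v+tD\sum_n(\int\varphi'_n\cdot v)S_n$ are realizable. They change neither $\zeta_n$ nor $\int\varphi'_n\cdot v$, whereas $\Phi^\kappa$ lowers the latter by $\kappa^2p(\zeta_n(v))^2$. Thus, for $t=\kappa^{-2}$,
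\[
\Phi'_{-t}\circ\Phi^\kappa\circ\Phi'_t(v)=\Phi^\kappa(v)+D\sum_np(\zeta_n(v))^2S_n .
\]
As $\kappa\to0$ this tends to $\Phi_{p^2,S}$.
\end{proof}

\section{Preparation II: Damping of Long Waves}

From now on $\|\cdot\|=\|\cdot\|_{5/2}$ and $[\cdot]=[\cdot]_{5/2}$ for fields, and $\omega_q=\max(2^{-q/4},2^{5q/2})$. On each torus, $\|\cdot\|$ is equivalent to the norm of $\Bc$.

\subsection{A multiplier of order $1/4$}

Let $\rho_0$ be the Gaussian with $\hat\rho_0=e^{-|\xi|^2}$. Fix a real, even $\rho\in C_c^\infty(\R^d)$ that is constant near the origin and close to $\rho_0$ in $W^{2,1}$. Such functions exist, since flattening $\rho_0$ on a ball of radius $r$ changes it by $O(r^d)$ in that norm. Put $\beta(\xi)=|\xi|^2\hat\rho(\xi)$. For $J\ge0$ and small $\gamma>0$, define
\[
\gamma_j=\gamma\,2^{-j/4},\qquad M(\xi)=\sum_{j=0}^J\gamma_j\,\beta(2^j\xi).
\]
Let $Q_j$ be the Fourier multiplier with symbol $\exp(-\gamma_j\beta(2^j\xi))$, and let $Q=Q_J\cdots Q_0$, with symbol $e^{-M}$. Since $\beta$ is the symbol of convolution with $-\Delta\rho\in L^1$, all partial products of the $Q_j$ have norm at most $2$ on $L^\infty$ when $\gamma$ is small. The damping rates are
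\[
\alpha_q=\gamma\,2^{q/4}\min(1,2^{J+q})^{7/4}\quad(q<0),\qquad\alpha_q=1\quad(q\ge0).
\]

\begin{lem}\label{rates}
There are $c_1,C_1>0$, independent of $J$ and $\gamma$, such that
\[
\|Q^nP_qv\|_\infty\le C_1e^{-c_1\alpha_qn}\|P_qv\|_\infty\qquad\text{for }q<0,\ n\ge0 .
\]
\end{lem}

\begin{proof}
Let $|\xi|$ lie in $[2^{q-1},2^{q+2}]$. Summing geometric series gives $\sum_j\gamma_j\min(1,|2^j\xi|^2)\asymp\alpha_q$. A single term shows that $\sum_j\gamma_j|2^j\xi|^2e^{-|2^j\xi|^2}\ge c\alpha_q$. Also,
\[
\big|\beta(\xi)-|\xi|^2e^{-|\xi|^2}\big|\le C\|\rho-\rho_0\|_{W^{2,1}}\min(1,|\xi|^2).
\]
So $M(\xi)\ge c'\alpha_q$ if $\rho$ was chosen close enough to $\rho_0$.

As $\beta$ is a Schwartz function vanishing to second order at $0$, we also have $|\nabla^iM|\le C_i\alpha_q2^{-iq}$ on this annulus. The kernel of $e^{-nM}$, smoothly cut off to the annulus, therefore has $L^1$ norm at most $C(1+n\alpha_q)^{d+1}e^{-c'n\alpha_q}$.
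\end{proof}

We use the adapted seminorms
\[
|v|_q=\sup_{n\ge0}e^{c_1\alpha_qn}\|Q^nP_qv\|_\infty\quad(q<0),\qquad|v|_q=\|P_qv\|_\infty\quad(q\ge0),
\]
and the norm $\|v\|'=\sup_q\omega_q|v|_q$. Then $\|v\|\le\|v\|'\le C_1\|v\|$, the heat flow does not increase $|\cdot|_q$, and
\begin{equation}\label{onestep}
|Qv|_q\le e^{-c_1\alpha_q}|v|_q\qquad(q<0).
\end{equation}

\subsection{Realization by stirring}

\begin{prop}\label{stir}
There is $C$ with the following property. For every sufficiently large power of two $N$, every sufficiently small $\gamma$ (depending on $N$), and every $J$, there is a path $a$ of period $2^JN$ whose Euler map $E$ satisfies
\[
[(E-Q)v]\le C\gamma N^{-3}\|v\| .
\]
The field $\nabla a$ and all its derivatives are bounded independently of $J$. For each $\tau$, the force in Lemma \ref{fast} satisfies {\rm(B1)} with constants independent of $J$.
\end{prop}

\begin{proof}
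The kernel $k(x,y)v=\nabla\rho(x-y)\odot v$ is supported away from the diagonal. It satisfies \eqref{trace}, because $\tr(\Kc k)=-2\nabla\rho\cdot\nabla\Delta\Nc=0$. So it is admissible, and $DG_kv=(\Delta\rho)*v$ on divergence free fields.

Take the word $h_\e=E_{\e U_l}\cdots E_{\e U_1}$ of Proposition \ref{linear}, with $s=4$. For small $\e$,
\begin{equation}\label{onelevel}
h_\e-\exp(\e^4DG_k)=\e^4DR'_\e,\qquad\|R'_\e\|_{-1\to4}\le CN^{-3}.
\end{equation}
Put $\e_j=\gamma_j^{1/4}$. Let $h^{(j)}$ be obtained from $h_{\e_j}$ by replacing each $U_i(x)$ with $2^jU_i(x/2^j)$. It is the conjugate of $h_{\e_j}$ by the dilation $v\mapsto v(\cdot/2^j)$.

Let $a$ run through $h^{(0)},\dots,h^{(J)}$ in turn, giving $h^{(j)}$ a time interval of length $\frac12(j+1)^{-2}$. The $\e_j$ decay geometrically, so the derivatives of $\nabla a$ are bounded as claimed. At each time only one field is active. The force is then a sum of three terms of the form $b(t)2^jV(x/2^j)$, with $V$ in a fixed finite list and all derivatives of $b$ bounded uniformly in $j$. This proves (B1).

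Since $\int\|\nabla a\|_{\Cc^{5/2}}dt\le C_N\gamma^{1/4}$, Lemma \ref{apriori} shows that all products $h^{(j)}\cdots h^{(0)}$ have norm at most $2$ for $\|\cdot\|$ when $\gamma$ is small. From the definition of the norms,
\[
\|v(2^j\cdot)\|_{\Cc^{-1}}\le C2^{-j/4}\|v\|,\qquad\|P_qD\sigma\|_\infty\le C\min(2^q,2^{-3q})\|\sigma\|_{\Cc^4}.
\]
Dilating \eqref{onelevel} therefore gives
\[
\|P_q(h^{(j)}-Q_j)v\|_\infty\le C\gamma N^{-3}\,2^{-j/2}\min(2^{q+j},2^{-3(q+j)})\,\|v\| .
\]
Now write
\[
E-Q=\sum_jQ_J\cdots Q_{j+1}(h^{(j)}-Q_j)h^{(j-1)}\cdots h^{(0)} .
\]
The multipliers on the left commute with $P_q$. Summing over $j\ge0$ yields $C\gamma N^{-3}2^{q/2}\|v\|$ for $q\le0$, and $C\gamma N^{-3}2^{-3q}\|v\|$ for $q>0$.
\end{proof}

The point of this estimate is that the error is small compared with the damping in every dyadic block. Put $\langle e\rangle=\sup_q\omega_q\alpha_q^{-1}\|P_qe\|_\infty$. If $e$ has period $2^JN$, then $P_qe=0$ unless $2^{J+q}\ge c/N$. Hence
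\begin{equation}\label{compare}
\langle e\rangle\le C\gamma^{-1}N^2\,[e].
\end{equation}
An error with $[e]\le C\gamma N^{-3}$ thus has $\langle e\rangle\le C/N$.

\section{SRB Measures and Extensive Entropy}

\subsection{Proof of Theorem 2}

We choose, in this order, coordinates, a long time $T_0$, a large $N$, a small $\gamma$, a feedback, a small amplitude $\eta$, and the forces. None of these choices depends on $J$, except for the number of scales that are stirred. The torus has side $L=2^JN$, with $J$ large. Below, $C$ and $c$ depend only on $\bg$ and $R$. It suffices to prove the estimates for smooth fields.

\medskip\noindent{\bf (A) Coordinates.}
Choose a real, even $\hat\phi\in C_c^\infty$ with $\sum_k\hat\phi(\xi+2\pi k)^2=1$, so that the integer translates of $\phi$ are orthonormal. For $1\le i\le m$ let $\phi^i=\sqrt2\cos(2\pi M_0\,i\,x_1)\phi$, where $M_0$ is a large integer. Then the $\phi^i_n$ are orthonormal and their spectra lie in $|\xi_1|\ge10$. The fields $V^i=(-\partial_1^{-1}\partial_2\phi^i,\phi^i)$, with third component zero if $d=3$, are divergence free Schwartz fields. Define
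\[
(Zv)^i_n=\int\phi^i_n\,v_2,\qquad\Jc z=\sum_{n,i}z^i_nV^i_n .
\]
Then $Z\Jc=I$. Both operators are bounded uniformly in $L$, and they involve only the blocks $q\ge0$. In particular $\langle\Jc z\rangle\le C\|z\|$.

Let $Y=\ker Z$, with the norm $\|\cdot\|'$. The coordinates of $u\in\Bc$ are given by
\[
u=\eta v,\qquad v=\Jc z+y .
\]
On $\Wc$ we have $\|v\|\le C$, and the same bound holds for tangent vectors of norm one.

\medskip\noindent{\bf (B) The feedback.}
Let $H=e^{T_0\Delta}$. Since the spectra above are compact, $\widetilde Z=ZH^{-1}$ and $H^{-1}\Jc$ are given by Schwartz functions. We claim that on any bounded set $X$, the map
\begin{equation}\label{target}
w\mapsto Hw+\Jc\bg(\widetilde Zw)
\end{equation}
is a limit in $\dist_{X,5/2}$ of maps $H\circ\Phi$, where $\Phi$ is a composition of kicks as in Proposition \ref{feedback}.

Each component of $(\widetilde Zw)_n$ has the form $\int(\dv A_n)\cdot w$, with $A$ an antisymmetric Schwartz matrix field. Replace $A$ by a Riemann sum over finitely many points of a fine grid $M_1^{-1}\Z^d$, and mollify the point masses at scale $r\ll1/M_1$. This changes the readings by $o(1)\|w\|_{\Cc^3}$. The new fields $\dv A$ are divergence free and supported in the periodic union $B$ of the closed balls of radius $r$ about the grid points. So are their integer translates, which supply the readings of neighboring cells.

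Next, $H^{-1}V^i=D\sigma^i$ for an $\Sy$-valued Schwartz function $\sigma^i$. Cut $\sigma^i$ off near $B$ and near infinity to obtain $S^i$. For small $r$ we can make $\|\sigma^i-S^i\|_{L^1}$ as small as we wish. By \eqref{norms} and the decay of the heat kernel,
\[
\Big[HD\sum_nc_n(\sigma^i-S^i)_n\Big]\le C(T_0)\,\|\sigma^i-S^i\|_{L^1}\sup_n|c_n| .
\]
Composing the kicks $\Phi_{g^i,S^i}$, where the $g^i$ are the components of $g$, proves the claim. Note that $u\mapsto\eta\Phi(u/\eta)$ is a composition of the same kind, with $g$ replaced by $\eta g(\cdot/\eta)$. It is therefore realizable for every $\eta>0$.

\medskip\noindent{\bf (C) One period.}
The period consists of four stages:
\begin{enumerate}
\item free evolution for time $T_0$;
\item the stirring of Proposition \ref{stir}, run quickly as in Lemma \ref{fast};
\item a realization of $u\mapsto\eta\Phi(u/\eta)$;
\item free evolution for time $T_0$.
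\end{enumerate}
During free evolution, $\partial_tv=\Delta v-\frac\eta2D(v\odot v)$. Consider data in a fixed ball of $\|\cdot\|$ and let $\eta$ be small. Duhamel's formula and parabolic smoothing show that the solution exists up to time $T_0$ and equals $Hv+O(\eta)$ there, in every norm $[\cdot]_s$. The same holds for its first variation. The constants do not depend on $L$.

By Lemma \ref{apriori}, the fields $EHv$ with $\|v\|\le C$ lie in a bounded set independent of $J$. We choose $\Phi$ by (B) for this set, then $\eta$ small, and then the forces in stages 2 and 3 with errors much smaller than $\eta$. In the variable $v$, the period map becomes
\[
f(v)=HEHv+\Jc\bg(\widetilde ZEHv)+e_0(v),
\]
where $e_0$ and its derivative are at most $\gamma N^{-3}$ in $[\cdot]$ on $\Wc$. Here and below, derivatives are evaluated on tangent vectors of norm one.

The force is smooth and satisfies (B1), and its time period does not depend on $J$. It has spatial period $L$ once $L$ is a multiple of the spatial period used in stage 3. The set $f(\Wc)$ is bounded in every $\|\cdot\|_s$, uniformly in $J$. Solutions starting in $\Wc\cap f(\Wc)$ therefore stay in a bounded set throughout the period, apart from the stirring field itself, whose gradient is bounded with all derivatives. This gives (B2).

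\medskip\noindent{\bf (D) Estimates in coordinates.}
By Proposition \ref{stir} and \eqref{compare}, $\langle H(E-Q)Hv\rangle\le C/N$ and $\langle e_0\rangle\le C/N$. Since $E-I$ has norm $O(\gamma)$, we have $\|\widetilde ZEHv-Zv\|\le C(T_0)\gamma$. On the blocks $q\ge0$, the operator $H^2Q$ has norm at most $Ce^{-cT_0}$.

Let $\delta'>0$. Taking $T_0$ large, then $N$ large, then $\gamma$ small, we obtain
\[
f(v)=H^2Qy+\Jc\bg(z)+e(v),\qquad\langle e\rangle\le\delta',\quad\langle de\rangle\le\delta',
\]
and also $\|ZH^2Qy\|\le\delta'\|y\|'$. The term $H^2Q\Jc z$ has been included in $e$. Applying $Z$ and $I-\Jc Z$ gives
\[
f_1=\bg(z)+Z(H^2Qy+e),\qquad f_2=H^2Qy+e_2,\qquad \langle e_2\rangle,\ \langle de_2\rangle\le C\delta' .
\]
The required bounds on $f_1$ follow for small $\delta'$. For $f_2$, \eqref{onestep} gives
\[
\omega_q|f_2|_q\le e^{-c_1\alpha_q}+C\delta'\alpha_q\le1-c\alpha_q\qquad(q<0),
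\]
provided $\delta'$ is small. For $q\ge0$ we have $\omega_q|f_2|_q\le Ce^{-cT_0}+C\delta'\le\frac12$. Only finitely many $q<0$ occur on a given torus, so $\|f_2\|'\le\theta<1$. The same computation applies to $df_2$. \hfill$\square$

\subsection{Proof of Theorem 1}

{\bf (A) The attractor.}
Apply Theorem 2 with $m=2$, $R=2$, a small $\delta$, and the uncoupled lattice map given in complex notation by $g(z)=z^2/|z|^2$ for $|z|\ge\frac12$. Write $z_n=r_ne^{i\vartheta_n}$, and let
\[
U=\{|r_n-1|<\tfrac14\text{ for all }n,\ \ \|y\|<1\}.
\]
The closure of $f(U)$ lies in $U$, and it is compact by parabolic smoothing. So $\Lambda=\bigcap_nf^n(U)$ is a nonempty compact invariant set. Part (a) follows from Theorem 2.

The map $f$ is smooth and $df$ is compact. Both $f$ and $df$ are injective, by backward uniqueness \cite{BT}. The theorems quoted in (C) are stated for globally defined maps. For $d=3$ we therefore multiply the nonlinear term in \eqref{NS} by a smooth compactly supported function of $\|u\|_{H^2}^2$, equal to one on a large ball. This does not change $f$ on $\Wc$, and it makes $f$ globally defined. Backward uniqueness persists, because differences of solutions and variations still satisfy $\|\partial_tw-\Delta w\|_{H^1}\le C\|w\|_{H^2}$.

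\medskip\noindent{\bf (B) Hyperbolicity.}
At points of $U$, split tangent vectors $\xi$ into
\[
\xi^u=(2\dot\vartheta_n)_n,\qquad\xi^s=\big((2\dot r_n)_n,\dot y\big),
\]
and give them the maximum norm in these components. This norm dominates the one in Theorem 2. In polar coordinates $g(r,\vartheta)=(1,2\vartheta)$, so
\[
\|(df\xi)^u-2\xi^u\|\le C\delta\|\xi\|,\qquad\|(df\xi)^s\|\le\theta'\|\xi\|,\qquad\theta'=\max(\theta,C\delta)<1 .
\]
The forward graph transform preserves the set of linear maps $\xi^u\mapsto\xi^s$ of norm at most one. The backward graph transform does the same for maps $\xi^s\mapsto\xi^u$. Both are contractions with ratio at most $(1+C\delta)/(2-C\delta)$, and their images have norm less than one.

Since $f|_\Lambda$ is a homeomorphism, their fixed points define a continuous invariant splitting $E^u\oplus E^s$ over $\Lambda$, with $\dim E^u=L^d$. On $E^u$ we have $\|\xi\|=\|\xi^u\|$, so $df$ expands by a factor between $2-C\delta$ and $2+C\delta$. On $E^s$ we have $\|\xi\|=\|\xi^s\|$, so $df$ contracts by the factor $\theta'$. Thus $\Lambda$ is a hyperbolic attractor, and (b) holds for small $\delta$.

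\medskip\noindent{\bf (C) The measure.}
We use three results about an injective $C^2$ map of a separable Banach space with injective, compact derivative.
\begin{itemize}
\item[(i)] Suppose a compact attractor has a continuous invariant splitting $E^u\oplus E^{cs}$ with $E^u\neq0$, such that the derivative uniformly expands $E^u$ and does not expand $E^{cs}$. Then it carries an SRB measure \cite[Sect.~2]{LLL}.
\item[(ii)] Every compactly supported invariant measure satisfies Ruelle's inequality: its entropy is at most the integrated sum of its positive exponents \cite{Th}.
\item[(iii)] Suppose such a measure has a positive exponent and no zero exponent almost everywhere. Then it is SRB if and only if equality holds in (ii) \cite[Theorems 1 and 2]{BY}. The dimension hypothesis of \cite{BY} is automatic for compact derivatives, as noted there.
\end{itemize}
A high iterate $f^k$ satisfies (i) o $\Lambda$ in the norm of $\Bc$, so it has an SRB measure $\mu_k$ there. By (iii), $\mu_k$ satisfies the entropy formula for $f^k$. Hence $\frac1k\sum_{i<k}f^i_*\mu_k$ satisfies it for $f$. By (ii) and the ergodic decomposition of entropy, so does almost every ergodic component $\mu$ of this measure. By (iii) such a $\mu$ is SRB, and its entropy is the sum of the $L^d$ exponents in (b). This proves (c). \hfill$\square$

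\subsection{Corollaries}

\begin{proof}[Proof of Corollary 3]
Let $u$ solve \eqref{NS} with viscosity one on the torus of side $L$, and put $\lambda=\nu L^2$. Then $\lambda L^{-1}u(\lambda t,Lx)$ solves \eqref{NS} on the unit torus with viscosity $\nu$ and a force of period $T/\lambda$. On the attractor of Theorem 1, its dissipation is at most $\nu\lambda^2K_1^2=\nu^3L^4K_1^2$.

Let $L$ be the largest power of two for which this does not exceed $\varepsilon$. Then $L\asymp\ell_K^{-1}$ and $\lambda\asymp t_K^{-1}$, and Theorem 1 applies when $\ell_K$ is small. It gives $n_\mu=L^d$ and an entropy per unit time of at least $(\lambda/T)L^d\log1.9$.
\end{proof}

For completeness, we recall why \eqref{RL} holds in the class considered. Any $L^2$-orthonormal fields $\phi_1,\dots,\phi_n$ of zero mean on the unit torus satisfy $\sum\|\nabla\phi_i\|^2_{L^2}\ge cn^{1+2/d}$. The linearized equation therefore expands $n$-dimensional volumes at a rate at most
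\[
n\|\nabla u\|_\infty-c\nu n^{1+2/d}\le t_K^{-1}\big(n-c\,\ell_K^2\,n^{1+2/d}\big).
\]
This is negative for $n>C\ell_K^{-d}$, and its maximum is at most $C\ell_K^{-d}t_K^{-1}$. Ruelle's inequality completes the argument.

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{apriori}]
Let $\kappa\in\{\frac14,\frac12\}$, and normalize $v$ so that $\|P_qv\|_\infty\le m_q:=\min(2^{\kappa q},2^{-sq})$. Let $b=\|\nabla a\|_{\Cc^s}$, so that $\|P_pa\|_\infty\le Cb\,2^{-p}\min(1,2^{-sp})$. Since $\dv(a\cdot\nabla v)=\dv(v\cdot\nabla a)$,
\[
D(a\odot v)=a\cdot\nabla v+(2\PP-I)(v\cdot\nabla a).
\]
We claim that
\[
\|P_qD(a\odot v)-a\cdot\nabla P_qv\|_\infty\le Cb\,m_q.
\]
Write $a=a'+a''$, where $a''=\sum_{p\ge q-4}P_pa$. The terms $[P_q,a'\cdot\nabla]v$ and $P_q(v\cdot\nabla a')$ involve only frequencies of $v$ comparable to $2^q$, and are bounded by $Cb\,m_q$. So is $a''\cdot\nabla P_qv$, since $\|a''\|_\infty\le Cb2^{-q}$. The remaining terms are $P_q\dv(a''\otimes v)$ and $P_q\dv(v\otimes a'')$. In them $P_pa$ meets only frequencies of $v$ below $C2^p$. As $\kappa<1$, they are bounded by
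\[
C2^q\sum_{p\ge q-4}\|P_pa\|_\infty\min(2^{\kappa p},1)\le Cb\,2^q\sum_{p\ge q-4}2^{-p}m_p\le Cb\,m_q .
\]
The projection $\PP$ is uniformly bounded on the blocks, and the claim follows.

For the quadratic term, with $\kappa=\frac14$,
\[
\|P_q\PP(v\cdot\nabla v)-v\cdot\nabla P_qv\|_\infty\le C\|v\|_2\,m_q.
\]
For $q\le0$ this follows from the divergence form. For $q>0$ it is the classical commutator and pressure estimate for the Euler equations \cite[Chapters 2 and 7]{BCD}. The inequalities of the lemma now follow from the maximum principle for $\partial_t+(a+\tau'v)\cdot\nabla-\tau\Delta$, applied to each $P_qv$.

For a fixed $a\in\Vc$, the norms $\|P_pa\|_\infty$ decay faster than any power of $2^p$. The same computation with inhomogeneous blocks then gives the estimate in $\Cc^s$ for every real $s$. The lowest block is bounded directly, using the boundedness of $D$. Existence of solutions follows by vanishing viscosity.
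\end{proof}

\begin{proof}[Proof of Lemma \ref{algebra}]
(a) The adjoint of $\Kc(x)$ is $u\mapsto-\partial_u\nabla^2\Nc(x)$, and $\nabla^2\Nc=c|x|^{-d}(I-d\,\hat x\otimes\hat x)$ with $c\ne0$ and $\hat x=x/|x|$. For $u=\hat x$ the derivative is a nonzero multiple of $\nabla^2\Nc$. For $u\perp x$ it is a nonzero multiple of $u\otimes\hat x+\hat x\otimes u$. These matrices are linearly independent as $u$ runs through an orthonormal basis containing $\hat x$. So the adjoint is injective.

(b) Suppose $A\in\Hc$ is orthogonal to all these maps. By continuity, $e\cdot A(\xi)e=0$ whenever $e\perp\xi$. The quadratic forms $q_i(e)=e\cdot A(\mathbf e_i)e$, where $\mathbf e_i$ is the standard basis, then satisfy $q_ie_j=q_je_i$. So $q_i(e)=(l\cdot e)e_i$ for some vector $l$, and $A(\xi)=\frac12(\xi\otimes l+l\otimes\xi)$. Since $A(\xi)$ is traceless, $l=0$.

(c) The rank is constant by homogeneity and rotation invariance. Write $\Kc=\Kc(x)$, and let $\sigma\otimes u$ denote the map $v\mapsto(u\cdot v)\sigma$. Then
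\[
\Theta_x\big((\sigma\otimes u')\otimes(\sigma'\otimes u)\big)=\big((u'\cdot\Kc\sigma')\,\sigma\otimes u,\ (u\cdot\Kc\sigma)\,\sigma'\otimes u'\big).
\]
Choosing $u'\cdot\Kc\sigma'=1$, we see that the range contains $(\sigma\otimes u,0)$ whenever $u\cdot\Kc\sigma=0$. It remains to check that these maps $\sigma\otimes u$ span the hyperplane $\tr(\Kc k)=0$.

Suppose a bilinear form $b(u,\sigma)$ vanishes whenever $u\cdot\Kc\sigma=0$. Then $b(u,\cdot)=c(u)\,\Kc^*u$ for each $u\ne0$. Since $\Kc^*$ is injective, linearity in $u$ forces $c(u)$ to be constant. So $b$ is a multiple of $u\cdot\Kc\sigma=\tr(\Kc(\sigma\otimes u))$, as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} A.~Agrachev and A.~Sarychev. Navier--Stokes equations: controllability by means of low modes forcing. {\em J. Math. Fluid Mech.} 7, 2005.

\bibitem{AV} S.~Armstrong and V.~Vicol. Anomalous diffusion by fractal homogenization. {\em Ann. PDE} 11, 2025.

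\bibitem{BCD} H.~Bahouri, J.-Y. Chemin and R.~Danchin. {\em Fourier Analysis and Nonlinear Partial Differential Equations}. Springer, 2011.

\bibitem{BT} C.~Bardos and L.~Tartar. Sur l'unicit\'e r\'etrograde des \'equations paraboliques et quelques questions voisines. {\em Arch. Rational Mech. Anal.} 50, 1973.

\bibitem{BPS} J.~Bedrossian and S.~Punshon-Smith. Chaos in stochastic 2d Galerkin--Navier--Stokes. arXiv:2106.13748.

\bibitem{BY} A.~Blumenthal and L.-S. Young. Entropy, volume growth and SRB measures for Banach space mappings. arXiv:1510.04312.

\bibitem{BY2} A.~Blumenthal and L.-S. Young. Absolute continuity of stable foliations for mappings of Banach spaces. {\em Comm. Math. Phys.} 354, 2017.

\bibitem{BS} L.~Bunimovich and Ya.~Sinai. Spacetime chaos in coupled map lattices. {\em Nonlinearity} 1, 1988.

\bibitem{Cad} M.~Cadiot. The Navier--Stokes equations are chaotic. arXiv:2612.09214.

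\bibitem{DN} A.~Duca and V.~Nersesyan. Bilinear control and growth of Sobolev norms for the nonlinear Schr\"odinger equation. {\em J. Eur. Math. Soc.} 27, 2025.

\bibitem{ER} J.-P. Eckmann and D.~Ruelle. Ergodic theory of chaos and strange attractors. {\em Rev. Mod. Phys.} 57, 1985.

\bibitem{FSS} U.~Frisch, Z.~S. She and P.-L. Sulem. Large-scale flow driven by the anisotropic kinetic alpha effect. {\em Physica D} 28, 1987.

\bibitem{KISZ} A.~Kostianko, A.~Ilyin, D.~Stone and S.~Zelik. Multi-vortices and lower bounds on the attractor dimensions for 2D Navier--Stokes equations. arXiv:2507.04645.

\bibitem{LLL} Z.~Lian, P.~Liu and K.~Lu. Existence of SRB measures for a class of partially hyperbolic attractors in Banach spaces. arXiv:1603.01582.

\bibitem{Lieb} E.~H. Lieb. On characteristic exponents in turbulence. {\em Comm. Math. Phys.} 92, 1984.

\bibitem{Liu} V.~X. Liu. A sharp lower bound for the Hausdorff dimension of the global attractors of the 2D Navier--Stokes equations. {\em Comm. Math. Phys.} 158, 1993.

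\bibitem{LWY} K.~Lu, Q.~Wang and L.-S. Young. Strange attractors for periodically forced parabolic equations. {\em Mem. Amer. Math. Soc.} 224, 2013.

\bibitem{MZ} A.~Mielke and S.~Zelik. Multi-pulse evolution and space-time chaos in dissipative systems. {\em Mem. Amer. Math. Soc.} 198, 2009.

\bibitem{Pol} P.~Pol\'a\v cik. High-dimensional $\omega$-limit sets and chaos in scalar parabolic equations. {\em J. Differential Equations} 119, 1995.

\bibitem{R1} D.~Ruelle. Large volume limit of the distribution of characteristic exponents in turbulence. {\em Comm. Math. Phys.} 87, 1982.

\bibitem{R2} D.~Ruelle. Characteristic exponents for a viscous fluid subjected to time dependent forces. {\em Comm. Math. Phys.} 93, 1984.

\bibitem{Th} P.~Thieullen. Fibr\'es dynamiques asymptotiquement compacts. Exposants de Lyapounov. Entropie. Dimension. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 4, 1987.

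\end{thebibliography}

\end{document}
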